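\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{Minimax Rates for Intrinsic Volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how accurately the area and the other intrinsic volumes of a domain $X\subset\R^d$ can be recovered from $n$ independent uniform points of $X$, when the reach of $\partial X$ is bounded below. For $1\le i\le d-1$, the minimax risk for $V_i$ has exact order $n^{-\gamma_i}$, where
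\[
\gamma_i=\frac{2}{d+1}\Bigl(1+\frac{d-1}{(d-i)(d+2)+4}\Bigr).
\]
The rate is $n^{-3/4}$ for the perimeter in the plane and $n^{-11/18}$ for the area in space. Each rate is faster than the rate at which $X$ itself can be reconstructed, and slower than the rate for the volume. The lower bounds already hold for smooth convex bodies. We also find the optimal rates for curvature measures.
\end{abstract}

\emergencystretch 3em
\section{Introduction}

How well can the area of a body be measured from points drawn at random inside it? This basic question of geometric inference can be asked for each of the \emph{intrinsic volumes} $V_0,\dots,V_d$. For a compact domain $X\subset\R^d$ with $C^{1,1}$ boundary, $V_d(X)$ is the volume $|X|$, and
\begin{equation}\label{eq:V}
V_i(X)=\frac{1}{(d-i)\,\omega_{d-i}}\int_{\partial X}S_{d-1-i}(W),\qquad 0\le i\le d-1 .
\end{equation}
Here $W$ is the shape operator, $S_k(W)$ is the $k$-th elementary symmetric function of its eigenvalues, and $\omega_k$ is the volume of the unit ball of $\R^k$. Thus $V_{d-1}$ is half the boundary area, $V_{d-2}$ is a multiple of the total mean curvature, and $V_0$ is the Euler characteristic.

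We work in the standard model of set estimation. The unknown domain belongs to the class $\CC$ of compact subsets of the unit ball such that a ball of fixed radius $r$ rolls freely on both sides of the boundary (Definition~\ref{def:class}). We observe $n$ independent points, uniformly distributed in $X$. The best possible accuracy is the \emph{minimax risk}
\[
\mathcal R_i(n)=\inf_{\widehat V}\ \sup_{X\in\CC}\ \E_X\bigl|\widehat V-V_i(X)\bigr|,
\]
where the infimum runs over all functions $\widehat V$ of the sample.

\paragraph{Previous work} Cohen-Steiner and Commaret \cite{PIV} used persistent homology to estimate all intrinsic volumes with an error linear in the Hausdorff distance between the data and $X$, for a class of sets much wider than $\CC$. They later proved continuity results for the whole normal cycle \cite{NormalCycle}. Earlier estimators of the area and of the curvature measures from a Hausdorff approximation appear in \cite{Aaron,Chazal}. The linear rate is optimal for arbitrary data. For a uniform sample it gives $(\log n/n)^{1/d}$.

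Reconstructing the boundary does better on $\CC$. It can be done with error $(\log n/n)^{2/(d+1)}$ \cite{Walther1}, and the perimeter of the planar $\alpha$-shape converges at the corresponding rate $n^{-2/3}$, up to logarithms \cite{AlphaShape}. For a smooth convex body, the intrinsic volumes of the convex hull of the sample have a bias of exact order $n^{-2/(d+1)}$ \cite{Barany,Reitzner}. Related models, in which points inside and outside $X$ are observed with labels, are studied in \cite{Cuevas,Jimenez,Kim}.

The minimax rate is known for the volume. It is $n^{-(d+3)/(2d+2)}$, both for convex bodies \cite{Gayraud,Baldin} and for $\CC$ \cite{Volume}. The volume is a linear functional of the indicator function of $X$, so the bias of a reconstruction can be removed by counting sample points. The other intrinsic volumes are nonlinear. We know of no earlier determination of $\mathcal R_i(n)$ for any $0<i<d$, and of no estimator that beats the exponent $2/(d+1)$ uniformly on $\CC$.

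\paragraph{Contributions} We find the order of $\mathcal R_i(n)$ in all these cases, with no logarithmic gap. Put
\[
\gamma_i=\frac{2}{d+1}\Bigl(1+\frac{d-1}{(d-i)(d+2)+4}\Bigr).
\]

\begin{theorem*}[Main Results]
Let $d\ge2$, $0<r<1$ and $1\le i\le d-1$. There are constants $c,C>0$, depending only on $d$ and $r$, such that the following holds for all large $n$. There is an estimator $\widehat V$ with
\[
\sup_{X\in\CC}\ \bigl(\E_X|\widehat V-V_i(X)|^2\bigr)^{1/2}\le C\,n^{-\gamma_i}.
\]
Conversely, for every estimator $\widehat V$ there is a smooth convex body $X\in\CC$ with
\[
\Prob_X\bigl(|\widehat V-V_i(X)|\ge c\,n^{-\gamma_i}\bigr)\ge \tfrac13 .
\]
In particular $\mathcal R_i(n)\asymp n^{-\gamma_i}$.
\end{theorem*}

The formula also gives the known exponent for the volume when $i=d$. The exponents increase strictly with $i$. In low dimensions they are as follows.
\begin{center}
\begin{tabular}{c|c|ccc}
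 & reconstruction & $V_1$ & $V_2$ & $V_3$\\ \hline
$d=2$ & $2/3$ & $3/4$ & $5/6$ & \\
$d=3$ & $1/2$ & $4/7$ & $11/18$ & $3/4$
\end{tabular}
\end{center}

The result has a local version. Let $C_i(X,\phi)$ be the integral of a function $\phi$ against the $i$-th curvature measure of $X$, obtained by inserting $\phi$ in the integral \eqref{eq:V}.

\begin{theorem}[Curvature measures]\label{thm:measures}
Let $0\le i\le d-1$ and let $\phi$ have $C^3$ norm at most $1$ on $B(0,2)$. Then $C_i(X,\phi)$ can be estimated with root mean square error at most $Cn^{-\gamma_{\max(i,1)}}$, uniformly on $\CC$. This rate is optimal for nonzero constant $\phi$ when $i\ge1$, and for nonzero multiples of $|x|^2$ when $i=0$.
\end{theorem}

The exponents are governed by the integer $q=d+1-i$. The sample locates $\partial X$ on patches of diameter $h=n^{-1/(d+1)}$. Oscillations of the boundary at a smaller wavelength $\sigma$ can change $V_i$ by $\sigma^2$. They cannot be located, but their average effect can be read from the rare clusters of $q$ sample points lying in a box of width $\sigma$ along the boundary. Our estimator is a sum over such clusters. For the lower bound, we use Cayley's determinantal operator to build two random oscillations that have the same joint law at any $q-1$ points, yet different mean intrinsic volumes.

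Several general ideas are borrowed. Correcting a preliminary estimate by $U$-statistics is classical for integral functionals \cite{Bickel,Robins}, and our linear term is the analogue of the volume correction in \cite{Volume}. Lower bounds from mixtures with matching moments come from \cite{Birge,Lepski}. The envelope in Section~\ref{sec:pilot} is a variant of the Lasry--Lions regularization \cite{Lasry}. The new ingredients are the localized kernels of Section~\ref{sec:upper} and the mixtures of Section~\ref{sec:lower}.

\section*{Outline}
\begin{itemize}
\item Section~\ref{sec:background} fixes the class of sets and recalls the first variation of the intrinsic volumes.
\item Section~\ref{sec:pilot} builds a smooth inner approximation of $X$ from half of the sample.
\item Section~\ref{sec:expansion} expands $V_i$ around this approximation.
\item Sections~\ref{sec:upper} and~\ref{sec:lower} prove the upper and the lower bound.
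\item Section~\ref{sec:measures} treats curvature measures.
\item Section~\ref{sec:computing} comments on computation and on the scope of the results.
\end{itemize}

\section{Rolling balls and intrinsic volumes}\label{sec:background}

\begin{definition}[The class $\CC$]\label{def:class}
A nonempty compact subset $X$ of the closed unit ball belongs to $\CC$ if, for each $p\in\partial X$, there is a unit vector $\nu$ such that the open balls $B(p-r\nu,r)$ and $B(p+r\nu,r)$ lie in $X$ and in $\R^d\setminus X$ respectively.
\end{definition}

Throughout, $c$ and $C$ are positive constants depending only on $d$ and $r$, and $n$ is large in terms of $d$ and $r$. We use the following standard facts \cite{Federer,Walther2}. For $X\in\CC$, the boundary is a $C^{1,1}$ hypersurface of area at most $C$, and $|X|\ge\omega_dr^d$. The signed distance $\delta_X$, negative inside $X$, has a $C$-Lipschitz gradient on $\{|\delta_X|\le r/2\}$. By Blaschke's rolling theorem, a smooth convex body in the unit ball with principal curvatures at most $1/r$ belongs to $\CC$.

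Fix $1\le i\le d-1$, write $V=V_i$, and set
\begin{equation}\label{eq:scales}
\begin{gathered}
q=d+1-i\in\{2,\dots,d\},\qquad \alpha=(q-1)(d+2)+4,\\
h=n^{-1/(d+1)},\qquad s=h^{(d-1)/\alpha},\qquad \sigma=hs .
\end{gathered}
\end{equation}
Then $\sigma^2=n^{-\gamma_i}$. We also put $H=C_0(\log n/n)^{1/(d+1)}$, where the constant $C_0$ is chosen in Section~\ref{sec:pilot}. Since $\alpha>d-1$, we have $H^5/h\le\sigma^2$.

Normals point outward, and $W$ is the differential of the normal. The \emph{Newton tensor} $T_k(A)$ of a symmetric tensor $A$ is the gradient of $S_{k+1}$ at $A$:
\begin{equation}\label{eq:newton}
T_k(A)^a_b=\frac1{k!}\,\delta^{a\,a_1\dots a_k}_{b\,b_1\dots b_k}A^{b_1}_{a_1}\cdots A^{b_k}_{a_k},
\end{equation}
where $\delta$ is the generalized Kronecker symbol. By antisymmetry, $\dive T_k(A)$ involves the derivatives of $A$ only through $\nabla_aA_{bc}-\nabla_bA_{ac}$. In particular $\dive T_k(W)=0$, by the Codazzi equation.

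\begin{proposition}[First variation \cite{Reilly}]\label{prop:variation}
If the boundary of a smooth domain $X_t$ moves with normal speed $w$, then
\[
\frac{d}{dt}V(X_t)=\frac1{\omega_{q-1}}\int_{\partial X_t}w\,S_{q-1}(W).
\]
\end{proposition}

\begin{lemma}[Glaeser's inequality]\label{lem:glaeser}
Let $g\ge0$ be a $C^{1,1}$ function on a complete Riemannian manifold, with $|\nabla^2g|\le L$. Then $|\nabla g|^2\le2Lg$.
\end{lemma}

\begin{proof}
Along the geodesic leaving $x$ in the direction of $-\nabla g$, Taylor's formula gives $0\le g(x)-t|\nabla g(x)|+Lt^2/2$. Take $t=|\nabla g(x)|/L$.
\end{proof}

\section{An inner approximation of the domain}\label{sec:pilot}

Let $\widehat X$ be a smooth domain with boundary $\Sigma$ and normal $\nu$. For a small function $\psi$ on $\Sigma$, let $\widehat X_\psi$ be the domain bounded by the normal graph $\{x+\psi(x)\nu(x)\}$. Let $P$ be the set of the first $\lfloor n/2\rfloor$ sample points.

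\begin{proposition}[Inner approximation]\label{prop:pilot}
One can construct from $P$ a smooth domain $\widehat X$ in the closed unit ball, whose boundary $\Sigma$ has reach at least $c$ and satisfies $|W|\le C$ and $|\nabla W|\le C/h$, with the following property. For each $X\in\CC$ there is an event $G$, depending only on $P$ and of probability at least $1-n^{-2}$, on which $X=\widehat X_f$ for a $C^{1,1}$ function $f$ with
\[
0\le f\le CH^2,\qquad |\nabla^2f|\le C .
\]
Moreover, for $1\le k\le d$,
\begin{equation}\label{eq:moments}
\E\Bigl[\one_G\int_\Sigma f^k\Bigr]\le Ch^{2k}.
\end{equation}
\end{proposition}

The sign of $f$ and the absence of a logarithm in \eqref{eq:moments} are what make the final rate exact.

\begin{proof}
\emph{Step 1: an envelope.} Fix a smooth, odd, nondecreasing, $1$-Lipschitz function $\varphi$, equal to the identity on $[-r/4,r/4]$ and constant on $[r/2,\infty)$. For $Y\in\CC$ put $u_Y=\varphi\circ\delta_Y$. These functions satisfy $|D^2u_Y|\le L$ on $\R^d$, with $L=L(d,r)$. Set
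\[
\eta=\min\Bigl(\frac r{10},\frac1{8L}\Bigr),\qquad L'=L+\frac1{4\eta},\qquad K=L+2L' .
\]
Call $Y\in\CC$ \emph{compatible} if $P\subset Y$. The true set $X$ is compatible. Call a function $g$ a \emph{majorant} if $g-\frac K2|\cdot|^2$ is concave and $g\ge u_Y$ for all compatible $Y$. The infimum $\hat u$ of all majorants is a majorant. For each vector $y$, the function
\[
\tfrac12\bigl(\hat u(\cdot+y)+\hat u(\cdot-y)\bigr)+\tfrac L2|y|^2
\]
is also a majorant, so it is at least $\hat u$. Hence $\hat u$ is $C^{1,1}$, with $-L\le D^2\hat u\le K$.

\emph{Step 2: a uniform bound.} Let $G$ be the event that every open ball of radius $r$ which meets $\{\delta_X\le-H^2\}$ contains a point of $P$. The center of such a ball is within $2r-H^2$ of the center of a ball of radius $r$ contained in $X$. So the ball covers a volume at least $cH^{d+1}$ of $X$. By the $\eps$-net theorem \cite{Blumer}, the probability that $N$ independent points miss some ball of measure at least $\eps$ is at most $C N^{d+1}2^{-\eps N/2}$. We fix $C_0$ so that $\Prob(G)\ge1-n^{-2}$.

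The complement of a compatible $Y$ is a union of open balls of radius $r$ that miss $P$. So on $G$ the set $Y$ contains $\{\delta_X\le-H^2\}$, which gives $\delta_Y\le\delta_X+H^2$. Thus $u_X+H^2$ is a majorant, and
\begin{equation}\label{eq:uniform}
u_X\le\hat u\le u_X+H^2\qquad\text{on }G .
\end{equation}

\emph{Step 3: a pointwise bound.} Fix $p\in\partial X$, with normal $\nu_p$. For compatible $Y$ write $v=u_Y-u_X$, and put
\[
t(p)=\sup_Y\,\bigl(v(p)+\eta|\nabla v(p)|^2\bigr)\ \ge 0 .
\]
By Taylor's formula, $u_X+t(p)+L'|\cdot-p|^2$ is a majorant. Hence $\hat u(p)\le t(p)$. We claim that
\begin{equation}\label{eq:tail}
\Prob\bigl(G\cap\{t(p)>t\}\bigr)\le C\exp\bigl(-cnt^{(d+1)/2}\bigr)\qquad\text{for }t\ge h^2 .
\end{equation}

Suppose that $G$ holds and that $v(p)+\eta|\nabla v(p)|^2>t$ for some compatible $Y$. Lemma~\ref{lem:glaeser}, applied to $H^2-v$, gives $\eta|\nabla v|^2\le(H^2-v)/2$. It follows that $|v(p)|\le H^2$ and $|\nabla v(p)|\le CH$. In particular $\nu'=\nabla u_Y(p)$ is a unit vector, and $\nabla v(p)=\nu'-\nu_p$. Consider the points
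\[
o=p-r\nu_p,\qquad o'=p+(r-v(p))\nu' .
\]
The ball $B(o,r)$ lies in $X$, while $B(o',r)$ misses $Y$ and therefore misses $P$. We have
\[
|o'-o|^2=(2r-v(p))^2-r(r-v(p))|\nabla v(p)|^2 .
\]
So the thickness $\tau=2r-|o'-o|$ of the lens $B(o,r)\cap B(o',r)$ satisfies
\[
\tau\ge v(p)+\tfrac r5|\nabla v(p)|^2>t+\tfrac r{10}|\nabla v(p)|^2 .
\]
The axis of the lens thus makes an angle at most $C\sqrt\tau$ with $\nu_p$. Hence the lens lies in the box centered at $p$ with side $C\tau$ in the direction $\nu_p$ and sides $C\sqrt\tau$ in the tangent directions. Its volume is at least $c\tau^{(d+1)/2}$.

Let $T=2^jt$ be such that $T\le\tau<2T$, and map the box of parameter $2T$ affinely onto the unit cube. The lens becomes a convex set of volume at least $c$, so it contains a cube of a fixed grid. Consequently $P$ misses one of at most $C$ deterministic subsets of $X$, each of volume at least $cT^{(d+1)/2}$. This has probability at most $C\exp(-cnT^{(d+1)/2})$. Summing over $j\ge0$ proves \eqref{eq:tail}.

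\emph{Step 4: smoothing.} Convolve $\hat u$ with an even smooth probability density at scale $h$, supported in $B(0,h)$, and add $Kh^2$. The result $\tilde u$ satisfies
\[
\hat u\le\tilde u\le\hat u+2Kh^2,\qquad |D^2\tilde u|\le K,\qquad |D^3\tilde u|\le C/h .
\]
Put $\widehat X=\{\tilde u\le0\}$, provided this set is nonempty and $|\nabla\tilde u|\ge\frac12$ on $\{\tilde u=0\}$. Otherwise let $\widehat X$ be the unit ball. In both cases the stated bounds on $\Sigma$ hold.

On $G$, Lemma~\ref{lem:glaeser} and \eqref{eq:uniform} give $|\nabla\tilde u-\nabla u_X|\le CH$, so the first case occurs. Along each normal line of $\Sigma$, both $\tilde u$ and $u_X$ increase with slope at least $\frac14$ up to distance $c$ from $\Sigma$. Hence $X=\widehat X_f$, where $f$ is defined by $u_X(x+f\nu)=0$ and satisfies $0\le f\le CH^2$. Differentiating this equation once gives $|\nabla f|\le CH$. Differentiating it twice gives $|\nabla^2f|\le C+Cf|\nabla W|\le C$.

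Finally, $x\mapsto p=x+f(x)\nu(x)$ is a $C$-bi-Lipschitz map from $\Sigma$ onto $\partial X$, and $f(x)\le4\tilde u(p)\le4t(p)+Ch^2$. Integrating \eqref{eq:tail} in $t$ and $p$ proves \eqref{eq:moments}.
\end{proof}

All the choices made here and in Section~\ref{sec:upper} can be made measurably in $P$.

\section{Intrinsic volumes of normal graphs}\label{sec:expansion}

Let $\widehat X$ and $\Sigma$ be as in Proposition~\ref{prop:pilot}. Call a $C^{1,1}$ function $\psi$ on $\Sigma$ \emph{admissible} if $|\psi|\le CH^2$, $|\nabla\psi|\le CH$ and $|\nabla^2\psi|\le C$. The normal coordinates $z=y+\tau\nu(y)$ have Jacobian $J(z)=\det(1+\tau W(y))$.

\begin{lemma}[Expansion around $\widehat X$]\label{lem:expansion}
For admissible $\psi$ and $\psi'$,
\begin{equation}\label{eq:lipschitz}
|V(\widehat X_\psi)-V(\widehat X_{\psi'})|\le C\|\psi-\psi'\|_\infty .
\end{equation}
Moreover, there are multilinear forms $\Theta_l(x)$ of norm at most $C$, depending only on $\Sigma$, such that for smooth admissible $\psi$,
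\begin{equation}\label{eq:expansion}
\begin{aligned}
\omega_{q-1}\bigl(V(\widehat X_\psi)-V(\widehat X)\bigr)={}&\int_\Sigma\psi\,S_{q-1}(W)\\
&+\sum_{l=2}^q\int_\Sigma\Theta_l\bigl[\nabla\psi,\nabla\psi,\underbrace{\nabla^2\psi,\dots,\nabla^2\psi}_{l-2}\bigr]+O(H^5/h).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be smooth and put $F=x+\psi\nu$. The metric induced by $F$ differs from that of $\Sigma$ by $O(H^2)$, and the unit normal of the graph is $\nu-\nabla\psi+O(H^2)$. For tangent vectors $a,b$,
\begin{align*}
\nabla^2F(a,b)={}&\bigl(\nabla^2\psi(a,b)-\langle Wa,b\rangle-\psi\langle Wa,Wb\rangle\bigr)\nu\\
&+d\psi(a)\,Wb+d\psi(b)\,Wa+\psi\,(\nabla_aW)b .
\end{align*}
Taking the inner product with the normal of the graph shows that its shape operator is
\begin{equation}\label{eq:shape}
W_\psi=W-\nabla^2\psi+O(H^3/h).
\end{equation}
For a family $\psi_t$, the normal speed times the area element is $\dot\psi_t\,J$ times the area element of $\Sigma$, and $J=1+O(H^2)$. Proposition~\ref{prop:variation}, applied to the segment from $\psi$ to $\psi'$, now gives \eqref{eq:lipschitz} for smooth functions. The general case follows by mollification, since the Hessians stay bounded and converge almost everywhere.

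Put $A_t=W-t\nabla^2\psi$. The same argument for the family $t\psi$ gives
\[
\omega_{q-1}\bigl(V(\widehat X_\psi)-V(\widehat X)\bigr)=\int_0^1\!\!\int_\Sigma\psi\,S_{q-1}(A_t)\,dt+O(H^5/h).
\]
We have $\frac d{dt}S_{q-1}(A_t)=-\langle T_{q-2}(A_t),\nabla^2\psi\rangle$. The Codazzi equation and the Ricci identity on $\Sigma$ give $|\dive T_{q-2}(A_t)|\le C|\nabla\psi|$. So an integration by parts on $\Sigma$ turns the double integral into
\[
\int_\Sigma\psi\,S_{q-1}(W)+\int_0^1(1-t)\int_\Sigma T_{q-2}(A_t)(\nabla\psi,\nabla\psi)\,dt+O(H^4).
\]
It remains to expand $T_{q-2}(A_t)$, which is a polynomial of degree at most $q-2$ in $\nabla^2\psi$.
\end{proof}

\section{The estimator and its rate}\label{sec:upper}

We apply \eqref{eq:expansion} to a smoothing of $f$ at scale $\sigma$, and write each term as an integral over a power of $X$.

Cover $\Sigma$ by at most $C$ patches which are graphs over balls of a fixed radius in tangent planes. Choose a subordinate partition of unity with bounded $C^2$ norms. In each chart, convolve with an even smooth probability density at scale $\sigma$. Multiply the result by the partition function, and sum over the charts. This defines a smoothing
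\[
\psi(x)=\int_\Sigma k(x,y)f(y)\,dy .
\]
The kernel $k(x,\cdot)$ has integral $1$ and is supported in a geodesic ball $N(x)$ of radius $C\sigma$. Its derivatives in $x$ therefore have integral zero, and
\[
|\nabla^jk|\le C\sigma^{1-d-j}\qquad(j=0,1,2).
\]
On $G$, the function $\psi$ is smooth and admissible, and $\|\psi-f\|_\infty\le C\sigma^2$.

\begin{definition}[The estimator]\label{def:estimator}
Let $\tau_*=CH^2$ be the upper bound for $f$ in Proposition~\ref{prop:pilot}. Put
\[
\beta(\tau)=C_1\sigma\sqrt{\tau+h^2},
\]
where $C_1$ is fixed in the next proof. For points $z_j=y_j+\tau_j\nu(y_j)$ close to $\Sigma$, define
\[
K_1(z_1)=\frac{\one\{0<\tau_1<\tau_*\}}{J(z_1)}\,S_{q-1}(W(y_1))
\]
and, for $2\le l\le q$,
\begin{align*}
K_l(z_1,\dots,z_l)={}&\frac{\one\{0<\tau_1<\tau_*\}\prod_{j=2}^l\one\{|\tau_j-\tau_1|\le\beta(\tau_1)\}}{J(z_1)\cdots J(z_l)}\\
&\times\int_\Sigma\Theta_l(x)\bigl[\nabla k(x,y_1),\nabla k(x,y_2),\nabla^2k(x,y_3),\dots,\nabla^2k(x,y_l)\bigr]dx .
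\end{align*}
Extend these functions by zero. Let $U_l$ be the average of $K_l$ over all ordered $l$-tuples of distinct points from the second half of the sample. The estimator $\widehat V$ is
\[
V(\widehat X)+\frac1{\omega_{q-1}}\sum_{l=1}^q|\widehat X|^l\,U_l ,
\]
truncated to an interval $[-C,C]$ that contains all values of $V$ on $\CC$.
\end{definition}

The conditions $|\tau_j-\tau_1|\le\beta(\tau_1)$ discard most tuples, which reduces the variance. They leave the mean unchanged.

\begin{lemma}[Mean of the kernels]\label{lem:mean}
On $G$ we have $\int_XK_1=\int_\Sigma f\,S_{q-1}(W)$ and, for $2\le l\le q$,
\[
\int_{X^l}K_l=\int_\Sigma\Theta_l[\nabla\psi,\nabla\psi,\nabla^2\psi,\dots,\nabla^2\psi].
\]
\end{lemma}

\begin{proof}
Near $\Sigma$, the set $X$ is $\{\tau\le f(y)\}$. This gives the first formula. For the second, fix $x$ and $\tau_1$. Integrating over $y_1$ produces the factor
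\[
g(x,\tau_1)=\int_\Sigma\nabla k(x,y)\,\one\{\tau_1\le f(y)\}\,dy .
\]
It vanishes unless $f$ takes the value $\tau_1$ somewhere in $N(x)$. By Lemma~\ref{lem:glaeser}, $\sqrt f$ is $C$-Lipschitz. So if $g(x,\tau_1)\ne0$, then on $N(x)$
\[
|f-\tau_1|\le C\sigma\sqrt{\tau_1}+C\sigma^2\le\beta(\tau_1),
\]
for a suitable constant $C_1$. In that case, integrating any of the other factors over its variable $z_j\in X$ gives
\[
\int_\Sigma\nabla^mk(x,y)\bigl(f(y)-\tau_1+\beta(\tau_1)\bigr)\,dy=\nabla^m\psi(x),\qquad m\in\{1,2\}.
\]
This does not depend on $\tau_1$. Finally, $\int_0^{\tau_*}g(x,\tau_1)\,d\tau_1=\nabla\psi(x)$.
\end{proof}

\begin{lemma}[Variance of the $U$-statistics]\label{lem:variance}
For $1\le l\le q$,
\[
\E\bigl[\one_G\Var(U_l\mid P)\bigr]\le Ch^{d+3}s^{-(l-1)(d+2)}\le C\sigma^4 .
\]
\end{lemma}

\begin{proof}
The bounds on $k$ give
\[
|K_l|\le C\sigma^{d-1}\,\sigma^{l(1-d)}\,\sigma^{-2(l-1)}=C\sigma^{-(l-1)(d+1)} .
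\]
Suppose $K_l(z_1,\dots,z_l)\ne0$. Since $\sigma/h\to0$, we have $\beta(\tau_1)\le(\tau_1+h^2)/2$. So the numbers $\tau_j+h^2$ are at least $h^2/2$ and are comparable to each other. The points $y_j$ lie within $C\sigma$ of each other. Hence, once one point of the tuple is fixed at height $\tau$, all the others lie in a set of volume at most $C\sigma^d\sqrt{\tau+h^2}$.

Hoeffding's variance formula \cite{Hoeffding} gives
\[
\Var(U_l\mid P)\le C\sum_{\emptyset\ne\Lambda\subset\{1,\dots,l\}}n^{-|\Lambda|}\int_{X^\Lambda}\Bigl(\int_{X^{\Lambda^c}}|K_l|\Bigr)^2 .
\]
On $G$, a term with $|\Lambda|=p$ is at most
\[
Cn^{-p}\sigma^{-2(l-1)(d+1)}\int_\Sigma\int_{-h^2/2}^{f(y)}\bigl(\sigma^d\sqrt{\tau+h^2}\bigr)^{2l-p-1}d\tau\,dy .
\]
By \eqref{eq:moments}, the expectation of this term on $G$ is at most
\[
Cn^{-p}\sigma^{-2(l-1)(d+1)}(\sigma^dh)^{2l-p-1}h^2=Ch^{d+3}s^{-2(l-1)-d(p-1)} .
\]
The largest case is $p=l$. By \eqref{eq:scales}, $h^{d+3}s^{-(q-1)(d+2)}=h^4s^4=\sigma^4$.
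\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
For every $X\in\CC$, we have $\E|\widehat V-V(X)|^2\le Cn^{-2\gamma_i}$.
\end{theorem}

\begin{proof}
On $G$, Lemmas~\ref{lem:expansion} and~\ref{lem:mean} and the bound $\|\psi-f\|_\infty\le C\sigma^2$ give
\[
V(X)=V(\widehat X)+\frac1{\omega_{q-1}}\sum_{l=1}^q\int_{X^l}K_l+O(\sigma^2+H^5/h).
\]
The conditional mean of $|\widehat X|^lU_l$ given $P$ is $(|\widehat X|/|X|)^l\int_{X^l}K_l$. The ratio of the volumes is $1+O(H^2)$, and the integral is $O(H^2)$ by Lemma~\ref{lem:mean}. So, before truncation, the estimator has conditional bias $O(\sigma^2)$ on $G$. Lemma~\ref{lem:variance} bounds its variance. Truncation can only reduce the error, and it limits the contribution of the complement of $G$ to $Cn^{-2}\le C\sigma^4$.
\end{proof}

\section{The lower bound}\label{sec:lower}

We construct two probability laws on convex bodies. The corresponding samples will be nearly indistinguishable, while the typical values of $V$ will differ by $c\sigma^2$.

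\subsection*{Cayley's operator}

Let $M$ range over the real $q\times q$ matrices. Cayley's operator is the differential operator of order $q$
\[
\DD=\det(\partial/\partial M_{ab}).
\]
Fix a smooth function $0\le\chi\le1$, compactly supported in $(-\frac12,\frac12)^{d-1}$ and equal to $1$ on $[-\frac14,\frac14]^{d-1}$. For $y\in\R^{d-1}$ put
\[
\bar y=(1,y_1,\dots,y_{q-1})\in\R^q,\qquad v(y)=\chi(y)\,\bar y,\qquad \zeta_M(y)=v(y)^TMv(y).
\]
This makes sense because $q\le d$.

\begin{lemma}[Action of Cayley's operator]\label{lem:cayley}\leavevmode
\begin{enumerate}
\item Let $v_1,\dots,v_k\in\R^q$ and let $\Phi$ be smooth on $\R^k$. Then
\[
\DD\bigl[\Phi(v_1^TMv_1,\dots,v_k^TMv_k)\bigr]=\sum_{|\Lambda|=q}\det(v_j)_{j\in\Lambda}^2\ \partial_\Lambda\Phi ,
\]
where $\Lambda\subset\{1,\dots,k\}$ and $\partial_\Lambda=\prod_{j\in\Lambda}\partial_j$.
\item Let $\mathcal E(M)=\int\zeta_M\,S_{q-1}(D^2\zeta_M)\,dy$. Then $\DD\mathcal E$ is a positive constant.
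\end{enumerate}
\end{lemma}

\begin{proof}
On the functions in (1), the matrix $(\partial/\partial M_{ab})$ acts as $\sum_jv_jv_j^T\partial_j$. The operators $\partial_j$ commute, so (1) is the Cauchy--Binet formula.

For (2), introduce $q$ points $y^1,\dots,y^q\in\R^{d-1}$ and the operator
\[
\mathcal L=\sum_I\det\bigl(\partial/\partial y^j_a\bigr)^2_{j<q,\ a\in I}\,,
\]
where $I$ ranges over the subsets of $\{1,\dots,d-1\}$ with $q-1$ elements. Expanding the determinants shows that, on the diagonal $y^1=\dots=y^q=y$,
\[
\mathcal L\bigl[\zeta(y^1)\cdots\zeta(y^q)\bigr]=(q-1)!\ \zeta(y)\,S_{q-1}(D^2\zeta(y)).
\]
By (1),
\[
\DD\prod_{j=1}^q\zeta_M(y^j)=\Pi\cdot\prod_{j=1}^q\chi(y^j)^2,\qquad\text{where }\Pi=\det(y^j_a-y^q_a)_{a,j<q}^2 .
\]
The polynomial $\Pi$ vanishes on the diagonal to order $2(q-1)$, which is the order of $\mathcal L$. So on the diagonal all derivatives of $\mathcal L$ must fall on $\Pi$, and only $I=\{1,\dots,q-1\}$ contributes. Viewing $\Pi$ as a homogeneous polynomial in the differences $y^j-y^q$, we get
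\[
(q-1)!\,\DD\mathcal E=\bigl(\Pi(\partial)\Pi\bigr)\int\chi^{2q}.
\]
For any nonzero real homogeneous polynomial $\Pi=\sum_\beta c_\beta x^\beta$, the number $\Pi(\partial)\Pi=\sum_\beta\beta!\,c_\beta^2$ is positive.
\end{proof}

Fix a nonzero smooth function $\rho\ge0$, compactly supported in $(-1,1)^{q\times q}$, and small enough that $\mu=\DD\rho$ satisfies $|\mu|\le2^{-q^2}$. Since $\int\mu=0$, the functions
\[
\pi_\pm=2^{-q^2}\pm\mu
\]
are probability densities on $[-1,1]^{q\times q}$. By Lemma~\ref{lem:cayley}(1), the values of $\zeta_M$ at any $q-1$ points have the same joint law under $\pi_+$ and $\pi_-$.

\subsection*{Two random convex bodies}

Start from the ball of radius $R=(1+r)/2$ centered at the origin. The top of its boundary is the graph of $b(x)=\sqrt{R^2-|x|^2}$. Let $\kappa$, $a$ and $\eps_0$ be small constants, chosen in this order.

Split $[-a,a]^{d-1}$ into $m$ cubes $Q$ of side $h$, with centers $x_Q$. Split $[-\frac14,\frac14]^{d-1}$ into cubes $\Gamma$ of side $s$, with centers $y_\Gamma$. For this purpose we change $h$ and $s$ by bounded factors, so that
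\[
\tfrac12n^{-1/(d+1)}\le h\le n^{-1/(d+1)},\qquad \tfrac12\eps_0m^{-1/\alpha}\le s\le\eps_0m^{-1/\alpha}.
\]
Then $\sigma=hs$ still satisfies $\sigma^2\asymp n^{-\gamma_i}$.

For each sign $\pm$, consider the random function
\begin{equation}\label{eq:w}
w(y)=A\cdot v(y)+\sum_\Gamma s^2\,\zeta_{M_\Gamma}\Bigl(\frac{y-y_\Gamma}s\Bigr).
\end{equation}
Here $A$ is uniform in $[-1,1]^q$, the matrices $M_\Gamma$ have density $\pi_\pm$, and all these variables are independent. There is a constant $C_2=C_2(d)$ with $|w|\le C_2\chi$ and $\|w\|_{C^2}\le C_2$.

Independently for each cube $Q$, let $w_Q$ be equal to $C_2\chi$ with probability $\frac12$, and to a copy of \eqref{eq:w} otherwise. Over $Q$, replace $b$ by
\[
F(x)=b(x)+\kappa h^2\,w_Q\Bigl(\frac{x-x_Q}h\Bigr).
\]
For $\kappa$ and $a$ small, the resulting body $X$ is smooth and convex, with principal curvatures at most $1/r$. So it belongs to $\CC$. We write $\E_\pm$ for the expectations under the two laws.

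\begin{lemma}[Separation of the intrinsic volumes]\label{lem:separation}
If $a$ is small enough, then
\[
|\E_+V(X)-\E_-V(X)|\ge c\sigma^2\qquad\text{and}\qquad\Var_\pm V(X)=o(\sigma^4).
\]
\end{lemma}

\begin{proof}
The integrand in \eqref{eq:V} is local, so perturbations with disjoint supports have additive effects on $V$. The cubes $Q$ contribute independent terms, each of size $O(h^{d+1})$ by Proposition~\ref{prop:variation}. So the variance is $O(mh^{2d+2})=O(h^{d+3})$. This is $o(\sigma^4)$ because $\alpha>4$.

Fix $Q$, the vector $A$ and a small cube $\Gamma$. Let $F_0$ be the function $F$ with $M_\Gamma=0$. Taking $M_\Gamma=M$ adds to $F_0$ a translate of $\kappa\sigma^2\zeta_M(x/\sigma)$. All graphs considered have slope $O(a)$ and bounded Hessian, so their shape operator is $-D^2F+O(a^2)$. By Proposition~\ref{prop:variation}, the change in $V$ is
\[
\frac{\kappa\sigma^{d+1}}{\omega_{q-1}}\Bigl(\int_0^1\!\!\int\zeta_M\,S_{q-1}\bigl(-D^2F_0-t\kappa D^2\zeta_M\bigr)\,dy\,dt+O(a^2)\Bigr),
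\]
where $D^2F_0$ is evaluated at the point corresponding to $y$. The double integral is a polynomial of degree $q$ in $M$, whose leading part is $(-\kappa)^{q-1}\mathcal E(M)/q$.

Integration against $\mu=\DD\rho$ annihilates polynomials of degree less than $q$. By Lemma~\ref{lem:cayley}(2), the change in $V$ therefore integrates against $\mu$ to
\[
-\sigma^{d+1}\bigl(c_0\kappa^q+O(\kappa a^2)\bigr),
\]
where $c_0>0$ depends only on $d$ and $q$. Choose $a$ so that the error is at most half of the main term. There are $(a/\sigma)^{d-1}$ pairs $(Q,\Gamma)$, and all contribute with the same sign.
\end{proof}

\subsection*{Indistinguishability of the samples}

It is convenient to observe a Poisson process on $X$ of intensity $\lambda=2n/(\omega_dr^d)$. Let $\mathbf P_\pm$ be its law when $X$ is drawn from one of the two laws above.

\begin{lemma}[Total variation bound]\label{lem:tv}
If $\eps_0$ is small enough, the total variation distance between $\mathbf P_+$ and $\mathbf P_-$ is at most $\frac14$.
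\end{lemma}

\begin{proof}
\emph{Step 1: reduction to one cube.} Over a cube $Q$, use the coordinates
\[
(y,z)\longmapsto\bigl(x_Q+hy,\ b(x_Q+hy)+\kappa h^2z\bigr).
\]
Their Jacobian is constant, and the intensity becomes $\theta=\lambda\kappa h^{d+1}\le C$. The body is random only in the region $\Omega=\{|z|\le C_2\chi(y)\}$. The processes in the $m$ copies of $\Omega$ are independent. The process outside them is independent of these, and has the same law for both signs.

Take as reference the Poisson process of intensity $\theta$ on the whole of $\Omega$. It corresponds to $w_Q=C_2\chi$. For $w$ as in \eqref{eq:w}, let $O_w=\{(y,z)\in\Omega:z>w(y)\}$. The process on $\Omega\setminus O_w$ has density
\[
L_w=\exp(\theta|O_w|)\,\one\{\text{no point lies in }O_w\}
\]
with respect to the reference. The two laws on one copy of $\Omega$ thus have densities $p_\pm=\frac12(1+\E_\pm L_w)\ge\frac12$. Their chi-square divergence $\int(p_+-p_-)^2/p_-$ is at most $\|\E_+L_w-\E_-L_w\|^2$, where the norm is that of $L^2$ of the reference law. A direct computation gives
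\[
\langle L_w,L_{w'}\rangle=\exp(\theta|O_w\cap O_{w'}|).
\]
Expanding the exponential, we obtain
\begin{equation}\label{eq:chaos}
\|\E_+L_w-\E_-L_w\|^2=\sum_{k\ge1}\frac{\theta^k}{k!}\int_{\Omega^k}\Delta_k^2,
\end{equation}
where
\[
\Delta_k=(\E_+-\E_-)\prod_{j=1}^k\one\{z_j>w(y^j)\}.
\]

\emph{Step 2: a pointwise bound.} Call a set $\Lambda\subset\{1,\dots,k\}$ of $q$ indices a \emph{cluster} if the points $(y^j,z_j)$, $j\in\Lambda$, form a set of diameter at most $Cs$. We claim that
\begin{equation}\label{eq:cluster}
|\Delta_k|\le Cs^{q+1}\cdot\#\{\text{clusters}\},
\end{equation}
with $C$ independent of $k$.

Replace $\one\{t>0\}$ by a smooth nondecreasing function $\vartheta(t)$, equal to $0$ for $t\le0$ and to $1$ for $t\ge\eps$, where $\eps\le s$. It suffices to prove \eqref{eq:cluster} uniformly in $\eps$. Change the laws of the matrices $M_\Gamma$ from $\pi_+$ to $\pi_-$ one at a time. Then $\Delta_k$ becomes a sum over $\Gamma$ of terms in which $M_\Gamma$ is integrated against $2\mu=2\DD\rho$.

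Integrate by parts in $M_\Gamma$, and apply Lemma~\ref{lem:cayley}(1). Put $\xi^j=(y^j-y_\Gamma)/s$, and bound the undifferentiated factors by $1$. The term of $\Gamma$ is then at most
\[
2s^{2q}\sum_\Lambda\det\bigl(v(\xi^j)\bigr)_{j\in\Lambda}^2\ \sup\ \E_A\prod_{j\in\Lambda}\vartheta'\bigl(z_j-w(y^j)\bigr).
\]
Here $\Lambda$ ranges over the sets of $q$ indices with $y^j\in\Gamma$, the expectation is over $A$ alone, and the supremum is over all the matrices.

Since $w$ is $C$-Lipschitz, the product vanishes unless $\Lambda$ is a cluster. On $\Gamma$ we have $\chi=1$, so $w(y^j)$ equals $A\cdot\bar y^j$ plus a term independent of $A$. Put $D_\Lambda=|\det(\bar\xi^j)_{j\in\Lambda}|\le C$. The first determinant is at most $D_\Lambda$ in absolute value, so we may assume that $D_\Lambda>0$. The linear map $A\mapsto(A\cdot\bar y^j)_{j\in\Lambda}$ has Jacobian $s^{q-1}D_\Lambda$. As $\int\vartheta'=1$, the expectation over $A$ is at most $(s^{q-1}D_\Lambda)^{-1}$. Each $\Lambda$ therefore contributes at most
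\[
2s^{2q}\,D_\Lambda^2\,(s^{q-1}D_\Lambda)^{-1}\le Cs^{q+1},
\]
and it contributes for at most one cube $\Gamma$. This proves \eqref{eq:cluster}.

\emph{Step 3: summation.} A given set $\Lambda$ is a cluster on a subset of $\Omega^k$ of volume at most $C^ks^{d(q-1)}$. By \eqref{eq:cluster}, the right side of \eqref{eq:chaos} is at most
\[
\sum_{k\ge q}\frac{C^k}{k!}\binom kq^2s^{2q+2+d(q-1)}\le Cs^\alpha .
\]
The chi-square divergence of the full observations is thus at most
\[
(1+Cs^\alpha)^m-1\le\exp(C\eps_0^\alpha)-1 .
\]
This is at most $\frac14$ for small $\eps_0$. The total variation distance is at most half of its square root.
\end{proof}

\begin{theorem}[Lower bound]\label{thm:lower}
For every estimator $\widehat V$ there is a smooth convex body $X\in\CC$ with $\Prob_X(|\widehat V-V(X)|\ge cn^{-\gamma_i})\ge\frac13$.
\end{theorem}

\begin{proof}
Since $\lambda|X|\ge2n$, the Poisson process has at least $n$ points with probability $1-o(1)$. In that case, $n$ of its points chosen at random form a uniform sample of $X$. We apply $\widehat V$ to them.

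Let $\Delta=|\E_+V-\E_-V|\ge cn^{-\gamma_i}$. By Lemma~\ref{lem:separation}, under each law, $V(X)$ is within $\Delta/4$ of its mean with probability $1-o(1)$. Suppose that $\Prob_X(|\widehat V-V(X)|\ge\Delta/4)<\frac13$ for every body in our construction. Then choosing the sign whose mean is closer to $\widehat V$ gives a test whose two error probabilities sum to at most $\frac23+o(1)$. By Lemma~\ref{lem:tv}, this sum is at least $\frac34$, which is a contradiction.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} are the main results stated in the introduction.

\section{Curvature measures}\label{sec:measures}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
Put $k=d-1-i$ and $\Phi(X)=\int_{\partial X}\phi\,S_k(W)$. Use the parameters \eqref{eq:scales} with $q=\min(k+2,d)$.

Under a motion with normal speed $w$, we have $\dot W=-\nabla^2w-wW^2$, and the area element changes at the rate $wS_1(W)$. We integrate by parts twice, using $\dive T_{k-1}(W)=0$ and $\nabla^2\phi=D^2\phi-(\partial_\nu\phi)W$ on the tangent space. This gives $\dot\Phi=\int w\,\mathcal P(x,\nu,W)$, where
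\[
\mathcal P=(k+1)\bigl(\phi\,S_{k+1}(W)+\partial_\nu\phi\,S_k(W)\bigr)-\langle T_{k-1}(W),D^2\phi\rangle ,
\]
with the conventions $T_{-1}=0$ and $S_d=0$. This polynomial has degree at most $q-1$ in $W$.

We claim that Lemma~\ref{lem:expansion} holds for $\Phi$, with $\mathcal P$ in place of $S_{q-1}$, without the factor $\omega_{q-1}$, and with an error $O(\sigma^2)$. The bound \eqref{eq:lipschitz} holds because $\mathcal P$ is bounded. For the expansion we distinguish two cases.

Suppose $k\ge1$. Then $q\ge3$ or $d=2$, so $2(d-1)<\alpha$ and $H^3\le\sigma^2$. On the graph of $t\psi$, the value of $\mathcal P$ is $\mathcal P(x,\nu,A_t)+O(H)$. The gradient of $\mathcal P$ in its last variable is a sum of Newton tensors of $A_t$ with $C$-Lipschitz coefficients, and of a tensor of the form \eqref{eq:newton} with one factor replaced by $D^2\phi$. So its divergence is bounded. The integration by parts in the proof of Lemma~\ref{lem:expansion} therefore goes through, with an error $O(H^3)$.

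Suppose $k=0$. Then $\mathcal P=\phi\,S_1(W)+\partial_\nu\phi$. The normal of the graph is $\nu-t\nabla\psi+O(H^2)$, and the gradient of $\mathcal P$ in $W$ is $\phi$ times the identity. So, up to $O(H^5/h)$, the only new terms are multiples of
\[
\int_\Sigma\psi\,\langle\nabla\psi,\nabla\phi\rangle=-\frac12\int_\Sigma\psi^2\,\Delta_\Sigma\phi=O(H^4).
\]

This proves the claim. Section~\ref{sec:upper} uses nothing else about $V$, so the upper bound follows.

For $i\ge1$ and constant $\phi$, optimality is Theorem~\ref{thm:lower}. For $i=0$ and $\phi=|x|^2/2$, we have $q=d$ and
\[
\mathcal P=d\,\langle x,\nu\rangle\,S_{d-1}(W)-\operatorname{tr}T_{d-2}(W).
\]
On the graphs of Section~\ref{sec:lower}, $\langle x,\nu\rangle=R+O(a)$. The second term has degree $d-2$, so its contribution is annihilated by $\mu$. The proof of Lemma~\ref{lem:separation} thus applies, with errors $O(a)$ in place of $O(a^2)$. The rest of the argument is unchanged.
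\end{proof}

\section{Computing the estimator}\label{sec:computing}

Once $\widehat X$ is known, the sums defining $\widehat V$ are sparse. By the support estimate in Lemma~\ref{lem:variance}, the expected number of $l$-tuples that contribute on $G$ is $O(nh^2s^{d(l-1)})$. So there are $O(n^{(d-1)/(d+1)})$ such tuples in total. The approximation $\widehat X$, however, is defined through an envelope over the whole class $\CC$. We make no claim about the cost of computing it. Any other construction satisfying Proposition~\ref{prop:pilot} gives the same rate.

Our estimator uses the uniformity of the sample and a known lower bound for $r$. The rolling condition cannot simply be dropped. Cutting a corner of side $\eps$ from a cube changes $V_1$ by an amount of order $\eps$, and goes unnoticed when $n\eps^d$ is small. On any class containing these bodies, the minimax risk for $V_1$ is at least $cn^{-1/d}$, which is the rate of \cite{PIV} up to a logarithm. We leave open the minimax rates of the other intrinsic volumes on such classes of singular sets.

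\end{document}
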